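# Coherent states and the algorithmic threshold of the QAOA for mixed spin glasses

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the quantum approximate optimisation algorithm (QAOA) for Ising spin glasses with an arbitrary finite mixture of interaction orders, letting the number of spins tend to infinity before the depth. We prove that, with angles independent of the size and of the disorder, the QAOA reaches the algorithmic threshold given by the extended Parisi functional. This was previously known only for the Sherrington–Kirkpatrick model. We first use the precession of a spin in a bosonic coherent state to show that the standard mixer can imitate arbitrary rotations of prescribed groups of spins. Subsequently a message passing iteration is realised as an approximate propagation of product states.

## 1 Introduction

The quantum approximate optimisation algorithm was proposed by Farhi, Goldstone and Gutmann in 2014 [FGG14]. In order to maximise a function $H$ on $\{\pm1\}^n$ one prepares the state

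$$\Psi=\mathrm e^{-i\beta_p\sum_jX_j}\,\mathrm e^{-i\gamma_p\hat H}\cdots\mathrm e^{-i\beta_1\sum_jX_j}\,\mathrm e^{-i\gamma_1\hat H}\,|+\rangle^{\otimes n},\qquad \hat H=H(Z_1,\dots,Z_n),\tag{1.1}$$

and measures all $Z_j$. Here $X,Y,Z$ are the Pauli matrices and $X|+\rangle=|+\rangle$. Mean-field spin glasses have become a standard test of this procedure, because their energy per spin in the state (1.1) has a computable limit as $n\to\infty$ [FGGZ22, BFM+22, BGMZ22]. The limit is described by one spin coupled to bosonic modes [BKL+25, BKS+26]. We denote its supremum over the angles by $\mathcal E_p$.

The classical benchmark is the *algorithmic threshold* $\mathsf{ALG}$, the infimum of an extended Parisi functional. Building on [Sub21, Mon19], El Alaoui, Montanari and Sellke showed that message passing achieves this value when the infimum is attained [AMS21]. Huang and Sellke proved that for even mixtures no algorithm with concentrated overlaps exceeds it [HS21].

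For the Sherrington–Kirkpatrick (SK) model it was conjectured in [BFM+22], and recently proved in [OAI26], that $\mathcal E_p$ tends to the ground state energy. This fails for pure interactions of even order $q\geq4$ [BGMZ22], and the question becomes whether the QAOA gets as far as $\mathsf{ALG}$. Boulebnane et al. [BKS+26] optimised the angles numerically for orders up to $17$ and for a family of mixtures. They found that progress slows down as the order grows, and they treat convergence to $\mathsf{ALG}$ as an assumption. Our aim is to prove that

$$\lim_{p\to\infty}\mathcal E_p\ \geq\ \mathsf{ALG}\tag{1.2}$$

holds for every finite mixture. We assume nothing about the parity of the interactions, about overlap gaps, or about the existence of a minimiser.

The method goes back to the work of Bolte and Glaser [BG05], who extended the semiclassical propagation of coherent states [CR97] to spin-orbit interactions. They replace the Hamiltonian by one that propagates coherent states exactly, and estimate the difference with Duhamel's principle. For fixed spin the outcome is a skew product: the classical orbit makes the spin precess and is not itself affected. We use this idea in two settings.

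The first is the spin-boson system, in which the bosons take the place of the orbital motion. A component of the state of amplitude $\delta$ is displaced by a distance of order $1/\delta$, so that $\delta^2$ plays the role of $\hbar$. Short pulses then rotate the spin of this component only, and a long echo transmits the effect to the main component. A construction of this kind, with selective rotations whose action on the main component cancels, is used in [OAI26] to produce a random longitudinal field in the SK model. For higher orders the echo does not produce such a field. We show that it produces an *independent spin glass whose mixture is the derivative of the original one*, and that the step can be iterated. The last derivative is a random field, through which groups of spins can be addressed separately.

The second setting is the system of $n$ spins, which we keep close to a product of spin-coherent states while it carries out a message passing iteration. As in [OAI26], each message omits the groups of spins that are waiting for it, and nonlinear functions are obtained from ensemble control [LK06]. An interaction of order $q$ requires $q-1$ messages to be present simultaneously, on spins that already hold other data. We make room for them with a small associative memory.

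In section 2 we define the models and the threshold and collect some elementary tools. Section 3 introduces the two types of coherent states together with their propagation estimates. The main results, Theorems 4.2 and 4.7, are derived in section 4, and consequences are discussed in section 5. An appendix relates the threshold to message passing.

## 2 Background

We fix a polynomial $\xi(t)=\sum_{q=1}^Qc_q^2t^q$ with $Q\geq2$ and $c_Q\neq0$, and consider

$$H(z)=\sum_{e\subset\{1,\dots,n\},\ 1\leq|e|\leq Q}J_e\,z^e,\qquad z^e=\prod_{i\in e}z_i .\tag{2.1}$$

The $J_e$ are independent centred Gaussian variables, of variance $\nu_e=q!\,c_q^2\,n^{1-q}$ when $|e|=q$. With $\Psi$ as in (1.1) we put

$$\mathcal E_p=\sup_{\gamma,\beta\in\mathbb R^p}\ \lim_{n\to\infty}\frac1n\,\mathbb E\langle\Psi,\hat H\Psi\rangle .$$

The limit exists by Proposition 3.1 below. Since angles may vanish, $\mathcal E_p$ is non-decreasing in $p$.

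For a step function $\mu:[0,1)\to[0,\infty)$ let $\Theta$ be the Cole–Hopf solution of

$$\partial_t\Theta+\tfrac12\xi''(t)\bigl(\partial_y^2\Theta+\mu(t)(\partial_y\Theta)^2\bigr)=0,\qquad\Theta(1,y)=|y| .$$

With a standard Gaussian variable $g$ we define

$$\mathsf P(\mu)=\mathbb E\,\Theta(0,c_1g)-\frac12\int_0^1t\,\xi''(t)\mu(t)\,dt,\qquad\mathsf{ALG}=\inf_\mu\mathsf P(\mu).\tag{2.2}$$

In [AMS21] the functional is extended by continuity to a larger class, which leaves the infimum unchanged. The infimum over non-decreasing $\mu$ is the ground state energy $\lim_n n^{-1}\mathbb E\max H$ [AC17].

The classical dynamics that will emerge is specified by a *scheme*. This is a sequence of smooth functions $f_t:[0,1]\times\mathbb R^t\to\mathbb R$, $0\leq t\leq T$, bounded and with bounded first derivatives, such that $|f_T|\leq1$. Let $x$ be uniform on $[0,1]$. Define recursively variables $m_t$ and a centred Gaussian vector $(y_t)$, independent of $x$, by

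$$m_t=f_t(x,y_0,\dots,y_{t-1}),\qquad\mathbb E\,y_sy_t=\xi'(\mathbb E\,m_sm_t).\tag{2.3}$$

The value of the scheme is

$$\mathcal A(f)=\sum_{t<T}\mathbb E[\partial_{y_t}f_T]\ \xi'(\mathbb E\,m_tm_T).\tag{2.4}$$

The following variant of the duality in [AMS21] is proved in the appendix.

**Proposition 2.1.** *The supremum of $\mathcal A(f)$ over all schemes is at least $\mathsf{ALG}$.*

As an intermediate step we allow more general circuits than (1.1). An *addressed circuit* is a finite sequence of gates, independent of $n$ and of the couplings, applied to $|+\rangle^{\otimes n}$. Each gate is either a *pulse* $\mathrm e^{-i\gamma\hat H}$ or a rotation $\bigotimes_iu(i/n)$ with a step function $u:(0,1]\to\mathrm{SU}(2)$. Overall phases will be ignored. An interval $S\subset(0,1]$, always of positive length, is identified with the set of sites $i$ with $i/n\in S$.

Rotations that depend nonlinearly on a field are provided by a version of the ensemble control of Li and Khaneja [LK06].

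**Lemma 2.2.** *Let $K\subset\mathbb R^m$ be compact with $K\cap(-K)=\emptyset$, and let $A$ be a continuous function from $K$ to the traceless hermitian $2\times2$ matrices. Then $\mathrm e^{-iA(y)}$ is a uniform limit on $K$ of finite products of factors $\mathrm e^{-i\beta X}$ and $\mathrm e^{-i\gamma y_jZ}$.*

*Proof.* The uniform limits form a closed group. The functions $A$ for which all $\mathrm e^{-i\tau A}$, $\tau\in\mathbb R$, lie in this group form a closed linear space, by the Lie product formula. This space is invariant under conjugation by the group. It therefore contains $\cos(a\cdot y)X\pm\sin(a\cdot y)Y$ for every $a\in\mathbb R^m$, and hence $\cos(a\cdot y)X$, $\sin(a\cdot y)Y$ and $\sin(a\cdot y)Z$. A continuous function on $K$ has both an even and an odd continuous extension to $K\cup(-K)$. By the Stone–Weierstrass theorem it is thus a uniform limit of cosine sums, and also of sine sums. ∎

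We finally record some Gaussian estimates. They hold *with high probability*, that is, with probability tending to one as $n\to\infty$, and their constants depend only on $\xi$. For $x^1,\dots,x^{q-1}\in\mathbb R^n$ define the local field

$$h_i(x^1,\dots,x^{q-1})=\sum J_{\{i,j_1,\dots,j_{q-1}\}}\,x^1_{j_1}\cdots x^{q-1}_{j_{q-1}},$$

where $i,j_1,\dots,j_{q-1}$ are distinct. For $q=1$ this is $J_{\{i\}}$. In euclidean norms, and for all arguments,

$$|h(x^1,\dots,x^{q-1})|\leq C\,n^{1-q/2}\,|x^1|\cdots|x^{q-1}| .\tag{2.5}$$

On $[-1,1]^n$ the field is thus $C$-Lipschitz in each argument, and $H$ is $C\sqrt n$-Lipschitz. If $F$ is the part of (2.1) belonging to a deterministic family of sets $e$, then, with sums over this family and maxima over $\{\pm1\}^n$,

$$\sum_e\nu_e\leq\eta n\ \Rightarrow\ \max|F|\leq C\sqrt\eta\,n,\qquad\quad\max_i\sum_{e\ni i}\nu_e\leq\eta\ \Rightarrow\ \max|\nabla F|\leq C\sqrt{\eta n}.\tag{2.6}$$

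Each of these three estimates is a union bound over $\mathrm e^{O(n)}$ Gaussian variables, indexed by the cube and by nets of unit spheres. The variances are at most $Cn^{1-q}$, $\eta n$ and $Q\eta$, respectively. The same bound shows that $\max|F|/n$ is bounded in $L^2$, so events of vanishing probability do not affect limiting energies.

## 3 Coherent states

### 3.1 Coherent states of the bosonic field

Let $\mathcal H=\mathbb C^2\otimes\mathcal F$, where $\mathcal F$ is the bosonic Fock space over $\ell^2$ with vacuum $|0\rangle$, and put $\Omega=|+\rangle\otimes|0\rangle$. Scalar products are linear in the second argument. The fields $\Phi(k)=a(k)+a^*(k)$ and the coherent states $|f\rangle=\mathrm e^{-i\Phi(f)}|0\rangle$ satisfy

$$\begin{gathered}\mathrm e^{-i\Phi(f)}\mathrm e^{-i\Phi(k)}=\mathrm e^{-i\operatorname{Im}\langle f,k\rangle}\mathrm e^{-i\Phi(f+k)},\qquad\langle0|f\rangle=\mathrm e^{-\|f\|^2/2},\\ \mathrm e^{i\Phi(f)}\,\Phi(k)\,\mathrm e^{-i\Phi(f)}=\Phi(k)-2\operatorname{Im}\langle f,k\rangle .\end{gathered}\tag{3.1}$$

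A *spin-boson circuit* consists of $m$ gates on $\mathcal H$. Gate $t$ is either a spin rotation $u_t(x)$, which may depend on a random label $x$, or a pulse $\mathrm e^{-i\gamma_tZ\Phi(k_t)}$ of some *type* $d_t\in\{0,\dots,Q-1\}$. Let $U_t$ be the product of the first $t$ gates and $Z(t)=U_t^*ZU_t$. The vectors $k_t$ are subject to

$$\langle k_s,k_t\rangle=\begin{cases}\xi^{(d+1)}(G_{st})&\text{if }d_s=d_t=d,\\0&\text{if }d_s\neq d_t,\end{cases}\qquad G_{st}=\mathbb E_x\langle Z(s)\Omega,Z(t)\Omega\rangle .\tag{3.2}$$

Since $Z(t)=Z(t-1)$ at a pulse, this is a recursion. To solve it, write $\xi^{(d+1)}(t)=\sum_ja_{dj}t^j$. Let $\kappa_d(v)$ be the image of $\bigoplus_j\sqrt{a_{dj}}\,v^{\otimes j}$ under an isometric embedding into $\ell^2$, with orthogonal ranges for different $d$. Then

$$\langle\kappa_d(v),\kappa_d(w)\rangle=\xi^{(d+1)}(\langle v,w\rangle),\tag{3.3}$$

and one may take $k_t=\kappa_{d_t}(Z(t-1)\Omega)$. In the presence of a label the argument is regarded as an $\mathcal H$-valued $L^2$-function.

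If the pulses are expanded in the eigenspaces of $Z$, (3.1) expresses $G_{st}$ as a finite sum of exponentials in the scalar products of the earlier vectors $k$. Hence $G$ does not depend on the choice of the maps $\kappa_d$. It depends continuously on these scalar products and real-analytically on the angles. By dominated convergence it is also continuous under almost sure convergence of the rotations $u_t(x)$. We define the *energy* of the circuit as

$$\mathcal E=-2\sum_{t\text{ of type }0}\gamma_t\,\operatorname{Im}\xi(G_{tm}).\tag{3.4}$$

For the states (1.1) the following decoupling is due to [BGMZ22, BKL+25, BKS+26]. We need it for addressed circuits and therefore give a short cavity proof.

**Proposition 3.1.** *For an addressed circuit $n^{-1}\mathbb E\langle\Psi,\hat H\Psi\rangle$ converges to the energy of the spin-boson circuit with the same angles and rotations, with all pulses of type $0$ and with $x$ uniform on $(0,1]$.*

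*Proof.* Let $Z_i(t)$ be the Heisenberg evolution of $Z_i$ after $t$ gates, and let $\langle\cdot\rangle$ be the expectation in $|+\rangle^{\otimes n}$. We allow a bounded number of sites to be deleted together with their couplings. Consider an ordered product of a fixed number of operators $Z_i(t)$ with $t\leq\tau$, and call the set of sites involved $I$. We claim that its averaged expectation equals, up to $o(1)$ uniformly in the sites, the expectation of the same product in independent spin-boson systems with labels $i/n$, $i\in I$.

This is clear for $\tau=0$. For the induction step we pass to the interaction picture with respect to the circuit from which $I$ is deleted as well, and mark the Heisenberg operators of that circuit by a prime. The product becomes a word in spin matrices on $I$ and factors

$$\exp\Bigl(\pm i\gamma_s\sum_{e\cap I\neq\emptyset}J_e\,Z^{e\cap I}\,Z'(s-1)^{e\setminus I}\Bigr),\qquad s\leq\tau .$$

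The couplings displayed are independent of $Z'$, and the sum of their variances is bounded. We expand the exponentials and average over these couplings with Wick's rule. The terms of order $2j$ are bounded in total by $C^j(2j-1)!!/(2j)!$, uniformly in $n$, so the limit can be taken term by term.

In a given pairing every pair carries a set $e$ with weight $\nu_e$. The choices in which some $e$ meets $I$ twice, or two of the sets $e\setminus I$ intersect, have total weight $O(1/n)$. In the other choices every site outside $I$ that occurs does so exactly twice, and the induction hypothesis applies to the operators $Z'$. A pair that joins pulse $s$ on the left to pulse $t$ on the right, at one site of $I$, then contributes in the limit

$$\sum_qq!\,c_q^2\,\frac{G_{st}^{\,q-1}}{(q-1)!}=\xi'(G_{st})=\langle0|\Phi(k_s)\Phi(k_t)|0\rangle .$$

This is Wick's rule for independent spin-boson systems, which proves the claim.

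Gaussian integration by parts gives

$$\mathbb E\langle\Psi,\hat H\Psi\rangle=\sum_e\nu_e\sum_{t\text{ a pulse}}i\gamma_t\,\mathbb E\bigl\langle[Z(t)^e,Z(m)^e]\bigr\rangle ,$$

and the claim, applied with $I=e$, yields (3.4). ∎

We now introduce a semiclassical parameter $\delta\to0$. Vectors may depend on $\delta$, and "bounded" means bounded uniformly in $\delta$. For bounded $f\in\ell^2$, a *packet at $f$* is a vector

$$\varphi=\sum_{j=1}^l\phi_j\otimes|f/\delta+g_j\rangle$$

with fixed $l$ and bounded $\phi_j\in\mathbb C^2$, $g_j\in\ell^2$. An *axis* is a traceless hermitian $2\times2$ matrix $N$ with $N^2=1$. The following facts are immediate from (3.1).

* A packet at $f$ is also a packet at $f+O(\delta)$.
* Spin matrices, and gates $\mathrm e^{-iN\Phi(k)}$ with bounded $k$, map packets at $f$ to packets at $f$.
* Packets at $f$ and $f'$ have a scalar product of size $O(\delta^\infty)$ if $\liminf\|f-f'\|>0$.

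A short pulse makes the spin precess in the classical field at the centre of the packet. This is the fixed-spin scenario of [BG05] for a linear coupling. We need it together with a cancellation of the first correction.

**Lemma 3.2.** *Let $\varphi$ be a packet at $f$, and let $P_j=\mathrm e^{-i\delta N_j\Phi(k_j)}$ with axes $N_j$ and bounded $k_j$.*

*(i) $P_j\varphi=\mathrm e^{2i\operatorname{Im}\langle f,k_j\rangle N_j}\varphi+O(\delta)$.*

*(ii) Suppose that $\operatorname{Im}\langle f,k_j\rangle=o(\delta)$ for $1\leq j\leq4$, that $N_3=N_1$ and $N_4=N_2$, and that $k_1+k_3$ and $k_2+k_4$ are $O(\delta)$. Then $P_4P_3P_2P_1\varphi=\varphi+o(\delta)$.*

*Proof.* Write $\varphi=T\varphi_0$ with $T=\mathrm e^{-i\Phi(f/\delta)}$ and a packet $\varphi_0$ at $0$. By (3.1),

$$T^*P_jT=\mathrm e^{2i\operatorname{Im}\langle f,k_j\rangle N_j}P_j .$$

The vectors $\Phi(k_j)\varphi_0$ and $\Phi(k_j)\Phi(k_l)\varphi_0$ are bounded. Duhamel's principle gives $\|(P_j-1)\varphi_0\|\leq\delta\|\Phi(k_j)\varphi_0\|$, which proves (i). In case (ii) we have $T^*P_jT=P_j+o(\delta)$ in norm, and a second application of Duhamel's principle gives

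$$P_4P_3P_2P_1\varphi_0=\varphi_0-i\delta\sum_jN_j\Phi(k_j)\varphi_0+O(\delta^2).$$

The sum is $O(\delta)$. ∎

### 3.2 Products of spin-coherent states

For spin $1/2$ every unit vector is a coherent state. Given a product state $\phi=\bigotimes_i\phi_i$, let $\Pi_i$ be the projector onto $\phi_i^\perp$ in the $i$-th factor. The Hilbert space norm is too strong for our purposes. Following Pickl [Pic11], we instead count the spins of a unit vector $\Psi$ that deviate from $\phi$,

$$d(\Psi,\phi)=\Bigl(\frac1n\sum_i\|\Pi_i\Psi\|^2\Bigr)^{1/2}.$$

A Hamiltonian that is linear in the spins propagates product states exactly. Comparison with it yields:

**Lemma 3.3.** *Let $F$ be a real multilinear polynomial, $y\in\mathbb R^n$ and $\phi'_i=\mathrm e^{-iy_iZ}\phi_i$. Suppose that $\phi_i$ is an eigenvector of $Z$ for all $i$ in a set $\mathcal C$. Then*

$$d(\mathrm e^{-iF(Z)}\Psi,\phi')\leq d(\Psi,\phi)+\Bigl(\frac1n\sum_{i\notin\mathcal C}\|(\partial_iF(Z)-y_i)\Psi\|^2\Bigr)^{1/2}.$$

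*Proof.* For $i\in\mathcal C$ the projector $\Pi_i'=\Pi_i$ commutes with $F(Z)$. For the other sites $F(Z)-Z_i\partial_iF(Z)$ commutes with $\Pi'_i$, so that by Duhamel's principle

$$\|\Pi_i'\mathrm e^{-iF(Z)}\Psi\|=\|\Pi'_i\mathrm e^{-iZ_i\partial_iF(Z)}\Psi\|\leq\|\Pi_i\Psi\|+\|(\partial_iF(Z)-y_i)\Psi\| .$$

The triangle inequality in $\mathbb R^n$ completes the proof. ∎

If $Z\phi_i=z_i\phi_i$, then $\|(Z_i-z_i)\Psi\|=2\|\Pi_i\Psi\|$. When this holds at all sites, the Lipschitz bound for $H$ gives, with high probability,

$$|\langle\Psi,\hat H\Psi\rangle-H(z)|\leq Cn\,d(\Psi,\phi).\tag{3.5}$$

## 4 Propagation of coherent states

We first show, within the spin-boson system, that addressed circuits achieve no more than the QAOA. We then return to finite $n$ and construct addressed circuits that achieve the value of any scheme.

### 4.1 Semiclassics with a single spin

Consider the unlabelled spin-boson circuits that consist of *mixers* $\mathrm e^{-i\beta X}$ and pulses of types $0,\dots,r$. Let $\mathcal R_r$ be the closure of the set of their energies. By Proposition 3.1, $\sup\mathcal R_0=\lim_p\mathcal E_p$. A pulse of type $d$ describes the evolution under an independent spin glass with mixture $\xi^{(d)}$. These additional types can be removed one at a time.

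**Proposition 4.1.** *For $0\leq r\leq Q-2$ one has $\mathcal R_{r+1}=\mathcal R_r$.*

*Proof.* Put $\zeta=\xi^{(r+1)}$, a non-constant polynomial with non-negative coefficients. In (3.2) the types $r$ and $r+1$ have covariances $\zeta$ and $\zeta'$. Fix a *target* circuit with $m$ gates, types at most $r+1$ and correlations $G$. Let $I$ be the set of times of its pulses of type $r+1$. After inserting gates with vanishing angles we may assume that $1\in I$ and that gate 2 is a mixer. If gate $t$ is a mixer, we also admit the time $t-\frac12$, at which half of it has been performed.

We may further assume that $\gamma_t\neq0$ for $t\in I$, and that

$$b_t(\lambda):=\sum_{s\in I,\ s<t}\gamma_s\operatorname{Im}\zeta(\lambda G_{st})\neq0\qquad\text{for all times }t>1\text{ and }\lambda\in\{1,2^{-1/2}\}.\tag{4.1}$$

Indeed, each $b_t(\lambda)$ is real-analytic in the angles. If only $\gamma_1$ and $\beta_2$ are non-zero, then

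$$G_{1t}=\cos2\beta-i\,\mathrm e^{-2\gamma_1^2\zeta'(1)}\sin2\beta,\qquad\beta=\beta_2\ \text{ or }\ \beta_2/2 .$$

As $\zeta'(\lambda)>0$, the function $b_t(\lambda)$ does not vanish identically. The assumption therefore holds on a dense set of angles, and the energy is continuous.

We replace every gate of the target by a block of mixers and pulses of types at most $r$, with angles depending on $\delta$. Put $\sigma_t=(-1)^{|I\cap[1,t]|}$, and $\alpha_t=\sigma_{t-1}\gamma_t/2$ for $t\in I$.

*The first block.* It consists of a pulse $E$ of type $r$ and angle $\alpha_1/\delta$, a mixer of angle $\delta$, and a pulse $E'$ of type $r$ and angle $-\alpha_1/\delta$. Since $E^*XE=XE^2$,

$$E'\mathrm e^{-i\delta X}E=E'E\,R,\qquad R=\mathrm e^{-i\delta XE^2}.$$

Decompose $\Omega=\Omega^++\Omega^-$ with $Z\Omega^\pm=\pm\Omega^\pm$, and set

$$\chi^\pm=-iXE^2\Omega^\pm,\qquad\chi=\chi^++\chi^-,\qquad\rho=\chi^+-\chi^-=-Z\chi .$$

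Then $\|\rho\|=1$ and

$$\psi:=R\Omega=\Omega+\delta\chi+O(\delta^2).$$

From now on we write the unitary of the new circuit as $VR$ and absorb $R^*$ into the maps $\kappa_d$. They still satisfy (3.3), and their derivatives are bounded on the unit ball uniformly in $\delta$. We abbreviate $\kappa=\kappa_r$. A pulse of type $d$ applied after $V$ now has the vector $\kappa_d(V^*ZV\psi)$. Conjugating it with a mixer gives a pulse about any axis $N$ in the span of $Y$ and $Z$, with vector $\kappa_d(V^*NV\psi)$. We denote the value of $V$ after block $t$ by $V_t$, so that $V_1=E'E$.

The vectors of $E$ and $E'$ are $\kappa(v_1)$ and $\kappa(v_1')$, where

$$v_1=RZ\Omega=Z\Omega+\delta\rho+O(\delta^2),\qquad v_1'=Z\psi=Z\Omega-\delta\rho+O(\delta^2).$$

Every later block with $t\in I$ will also contain two long pulses $E,E'$ of type $r$, with angles $\pm\alpha_t/\delta$ and vectors $\kappa(v_t),\kappa(v_t')$. We shall prove that, as for $t=1$,

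$$v_t'-v_t=-2\sigma_{t-1}\,\delta\,\rho+o(\delta).\tag{4.2}$$

By (3.1) this implies that, up to a scalar phase,

$$E'E=\mathrm e^{-i\gamma_tZ\Phi(\hat k_t)},\qquad\hat k_t:=\sigma_{t-1}\frac{\kappa(v_t)-\kappa(v'_t)}{2\delta}=\mathrm d\kappa(v_t)\rho+o(1).\tag{4.3}$$

*The induction hypothesis.* For every pulse $t>1$ of the target put $v_t=V_{t-1}^*ZV_{t-1}\psi$. If its type is $d\leq r$, put $\hat k_t=\kappa_d(v_t)$. Let $\hat U_t$ be the product of the target gates up to time $t$, with each $k_s$ replaced by $\hat k_s$. Define

$$w_t=\hat U_t^*Z\hat U_t\Omega,\qquad D_t=\sum_{s\in I,\ s\leq t}\gamma_s\,\kappa(v_s).$$

We prove the following statements along with (4.2).

* **(a)** For every packet $\varphi$ at $0$, the vector $V_t\varphi$ is within $o(\delta)$ of a packet at $0$. Moreover, $V_t\varphi=\hat U_t\varphi+o(1)$ up to a phase that does not depend on $\varphi$.
* **(b)** $V_t\chi^\pm$ is within $o(1)$ of a packet at $\pm D_t$ on which $Z=\pm\sigma_t$.
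* **(c)** The scalar products of the $\hat k_s$, $s\leq t$, converge to those of the target vectors $k_s$.

The $w_s$ are packets at $0$. Hence (a) implies $V_t^*ZV_t\psi=w_t+o(1)$, and in particular $v_s=w_{s-1}+o(1)$ for all pulses $s\leq t+1$. By (c), $\langle w_s,w_{s'}\rangle\to G_{ss'}$ at all times up to the next pulse.

Statement (c) at a pulse $t$ follows from the hypotheses at time $t-1$, together with (4.2) when $t\in I$. To see this, note that $\rho$ is a sum of packets at $\pm\gamma_1\kappa(v_1)$, and $\|\kappa(v_1)\|^2=\zeta(1)>0$. Thus $\langle\rho,v_s\rangle\to0$, while $\langle v_s,v_{s'}\rangle\to G_{ss'}$. Differentiating (3.3) gives

$$\begin{aligned}\langle\kappa(v),\mathrm d\kappa(w)\rho\rangle&=\zeta'(\langle v,w\rangle)\langle v,\rho\rangle,\\ \langle\mathrm d\kappa(v)\rho,\mathrm d\kappa(w)\rho\rangle&=\zeta'(\langle v,w\rangle)+\zeta''(\langle v,w\rangle)\langle v,\rho\rangle\langle\rho,w\rangle .\end{aligned}$$

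In the limit the vectors (4.3) therefore have covariance $\zeta'(G)$ and are orthogonal to the vectors $\hat k_s$ of all types $d\leq r$. This is (c).

For $t=1$, (a) and (b) follow from (4.3) and the definition of $\chi^\pm$. It remains to establish (a), (b) and (4.2) for the later blocks.

*Pulses of type at most $r$.* These are copied. They commute with $Z$ and have bounded vectors, so they preserve (a) and (b).

*Mixers.* We replace $\mathrm e^{-i\beta X}$ by $\mathrm e^{-i\beta X/2}P\,\mathrm e^{-i\beta X/2}$, where $P$ is a pulse of type $r$ and angle $\pi\delta/(4b_{t-1/2}(1))$. Its vector is $k=\kappa(w_{t-1/2})+o(1)$, so that $\operatorname{Im}\langle D_{t-1},k\rangle\to b_{t-1/2}(1)$. The block maps packets at $0$ exactly to packets at $0$, and $P=1+O(\delta)$ on them by Lemma 3.2(i). This gives (a). On packets at $\pm D_{t-1}$ the same lemma gives $P=\pm iZ+o(1)$. Since $\mathrm e^{-i\beta X/2}Z\mathrm e^{-i\beta X/2}=Z$, (b) follows.

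*Pulses of type $r+1$.* Let $t\in I$, $t>1$. We write $V,D,\sigma$ for the quantities at time $t-1$, and $\alpha=\alpha_t$, $v=v_t$, $k=\kappa(v)$. The block is $E'FE$, where

$$E=\mathrm e^{-i\alpha Z\Phi(k)/\delta},\qquad F=P_4P_3P_2P_1 .$$

The $P_j$ are pulses of type $r$ about the axes $N_1=N_3=Z$ and $N_2=N_4=N:=(Z+Y)/\sqrt2$. Their angles are $\delta\theta,\ \delta\theta',\ -\delta\theta,\ -\delta\theta'$, with

$$\theta=\frac{\pi}{4b_t(1)},\qquad\theta'=\frac{\pi}{4b_t(2^{-1/2})}.$$

Their vectors are $\kappa(u_j)$, where

$$u_j=V^*E^*A_jEV\psi,\qquad A_j=(P_{j-1}\cdots P_1)^*N_j(P_{j-1}\cdots P_1).$$

We first show that the main component of the state feels no classical field during $F$. Let $\Psi^\pm$ be the parts of $EV\psi$ on which $Z=\pm1$. By (a) and (b), $\Psi^\pm$ is within $o(\delta)$ of a sum of packets at $\pm\alpha k$ and at $\pm(\sigma D+\alpha k)$. The centres belonging to $\Psi^+$ differ from those belonging to $\Psi^-$ by

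$$2\alpha k,\qquad\sigma D+2\alpha k\qquad\text{or}\qquad2\sigma D+2\alpha k .$$

These vectors stay away from zero, because $\alpha\neq0$, $\|k\|^2=\zeta(1)$ and $\operatorname{Im}\langle D,k\rangle\to b_t(1)\neq0$. The operator $A_j$ is self-adjoint and preserves packets. Consequently

$$\operatorname{Im}\langle v,u_j\rangle=2\operatorname{Im}\langle\Psi^+,A_j\Psi^-\rangle=o(\delta).$$

As $\zeta$ has real coefficients, (3.3) gives

$$\operatorname{Im}\langle k,\kappa(u_j)\rangle=o(\delta).\tag{4.4}$$

By Lemma 3.2(i), each $P_j$ therefore acts as $1+O(\delta)$ on packets at $\pm\alpha k$. It follows that

$$u_j=V^*E^*N_jEV\Omega+O(\delta).\tag{4.5}$$

In particular $u_3-u_1$ and $u_4-u_2$ are $O(\delta)$. Lemma 3.2(ii) now applies and shows that

$$FE\varphi=E\varphi+o(\delta)\qquad\text{for every packet }\varphi\text{ at }0.\tag{4.6}$$

We next turn to the small component. One has $E^*NE=(Z+YE^2)/\sqrt2$. For $s\in I$, $s<t$, the vector $Vv_s$ is within $o(1)$ of a packet at $0$, whereas $YE^2V\Omega$ is within $o(1)$ of a sum of packets at $\pm2\alpha k$. By (4.5), $\langle v_s,u_j\rangle$ thus tends to $G_{st}$ for odd $j$ and to $G_{st}/\sqrt2$ for even $j$. Together with (4.4) this gives

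$$\operatorname{Im}\langle D+\sigma\alpha k,\kappa(u_j)\rangle\ \longrightarrow\ \begin{cases}b_t(1)&j=1,3,\\ b_t(2^{-1/2})&j=2,4.\end{cases}$$

Up to $o(1)$, the vector $EV\chi^\pm$ is a packet at $\pm(D+\sigma\alpha k)$. By Lemma 3.2(i) the four pulses act on such packets as $\pm iZ,\ \pm iN,\ \mp iZ,\ \mp iN$, again up to $o(1)$. Their product is $(NZ)^2=iX$, so that

$$FEV\chi^\pm=iX\,EV\chi^\pm+o(1).\tag{4.7}$$

The vector of the closing pulse $E'$ is $\kappa(v_t')$, with

$$v_t'-v=V^*E^*(F^*ZF-Z)EV\bigl(\Omega+\delta\chi+O(\delta^2)\bigr).$$

The contribution of $\Omega$ is $o(\delta)$, by (4.6) applied to the packets that approximate $V\Omega$ and $ZV\Omega$. By (4.7), $F$ changes the value of $Z$ on $EV\chi^\pm$ from $\pm\sigma$ to $\mp\sigma$. The contribution of $\delta\chi$ is therefore $-2\sigma\delta\rho+o(\delta)$, which proves (4.2).

Statement (a) now follows from (4.6) and (4.3). Finally, $E'$ moves (4.7) to a packet at

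$$\pm\bigl(D+\sigma\alpha(k+\kappa(v_t'))\bigr)=\pm D_t+O(\delta),$$

on which $Z=\mp\sigma=\pm\sigma_t$. This is (b), and the induction is complete.

*The energy.* Put $v_*=V_m^*ZV_m\psi=w_m+o(1)$. The contributions to (3.4) of the copied pulses of type $0$ converge to the energy of the target. Other pulses contribute only when $r=0$. In that case a short pulse gives $O(\delta)$. By (4.2), a pair of long pulses gives

$$-\frac{2\alpha_t}\delta\operatorname{Im}\bigl[\xi(\langle v_t,v_*\rangle)-\xi(\langle v'_t,v_*\rangle)\bigr]=O(|\langle\rho,v_*\rangle|)+o(1)=o(1).$$

Hence the energy of the target lies in $\mathcal R_r$. ∎

After $Q-1$ steps the covariance of the new type is constant. We then obtain:

**Theorem 4.2.** *The limiting energy per spin of any addressed circuit can be approximated arbitrarily well by that of a state (1.1), with depth and angles independent of $n$ and of the couplings.*

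*Proof.* By Propositions 3.1 and 4.1 it suffices to show that this energy lies in $\mathcal R_{Q-1}$. All pulses of type $Q-1$ have the same non-zero vector, and it is orthogonal to the vectors of the other types. Splitting off its mode from $\mathcal F$ turns these pulses into $\mathrm e^{-i\gamma gZ}$, where $g$ is a non-degenerate centred Gaussian label.

Let $x(g)$ be the distribution function of $|g|$ evaluated at $|g|$, which is uniformly distributed. To a step function $u$ of the addressed circuit we assign

$$\tilde u(g)=u(x(g))\quad(g>0),\qquad\tilde u(g)=Xu(x(g))X\quad(g<0).$$

Apply Lemma 2.2 on compact subsets of $(0,\infty)$ that avoid the jumps. It gives products of mixers and pulses of type $Q-1$ that converge to $\tilde u(g)$ for almost all $g>0$. Every such product $W$ satisfies $W(-g)=XW(g)X$, so the convergence extends to almost all $g<0$. The energy of the circuit with the rotations $\tilde u$ therefore lies in $\mathcal R_{Q-1}$.

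The tensor product of $X$ with the parity of the remaining bosons fixes $\Omega$, commutes with all $Z\Phi(k)$, and reverses $Z$. It maps the circuit with label $g$ to that with label $-g$. The integrand in (3.2) is thus even in $g$. By induction on the gates, the rotations $\tilde u(g)$ and $u(x)$ lead to the same $G$, and hence to the same energy. ∎

### 4.2 Classical dynamics of product states

A *configuration* is a sequence, indexed by $n$, of product states $\phi$ that may depend on the couplings. We call it *reachable* if for every $\varepsilon>0$ some addressed circuit produces states $\Psi$ with $\limsup_n\mathbb E\,d(\Psi,\phi)\leq\varepsilon$. Reachability is preserved by addressed rotations. By the triangle inequality it is also preserved under limits with respect to $\limsup_n n^{-1}\sum_i\mathbb E\|\Pi_i-\Pi_i'\|^2$.

We say that $\phi$ is *classical* on a set of sites if $Z\phi_i=z_i\phi_i$ there. To *flip* a site means to apply $X$ to it. By $z|_S$ we denote the vector that agrees with $z$ on $S$ and vanishes elsewhere, and we put $\operatorname{sgn}0=1$.

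Let $\phi$ be reachable and let $S$ be an interval. A random vector $y=(y_i)_{i\in S}$ is *available on $S$* if the following holds for every $\gamma\in\mathbb R$ and every reachable $\phi'$ that agrees with $\phi$ outside $S$: applying $\mathrm e^{-i\gamma y_iZ}$ to $\phi'_i$ for all $i\in S$ gives a reachable configuration. Available vectors form a linear space that contains the constants. Moreover, $y$ is available if for every $\varepsilon>0$ there is an available $y'$ with $|y-y'|\leq\varepsilon\sqrt n$ with high probability.

**Lemma 4.3.** *Let $\phi$ be reachable.*

*(i) If $S,S_1,\dots,S_{q-1}$ are disjoint intervals and $\phi$ is classical on the $S_j$, then $h(z|_{S_1},\dots,z|_{S_{q-1}})$ is available on $S$.*

*(ii) Let $y^1,\dots,y^m$ be available on $S$, write $y_i=(y_i^1,\dots,y_i^m)$, and let $f:\mathbb R^m\to\mathbb R$ be continuous. Suppose that*

$$\lim_{\eta\to0}\limsup_n\frac1n\,\mathbb E\,\#\{i\in S:\ |y_i|>1/\eta\ \text{ or }\ |f(y_i)|<\eta\}=0 .\tag{4.8}$$

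*Then flipping the sites $i\in S$ with $f(y_i)<0$ gives a reachable configuration.*

*Proof.* (i) Partition $(0,1]$ into cells of length at most $\eta$, such that each of the given intervals is a union of cells. Let $\tau$ assign a sign to every cell. Conjugating a pulse with flips produces $\mathrm e^{-i\gamma H(\tau Z)}$. These gates commute, so every real linear combination of the Hamiltonians $H(\tau Z)$ generates addressed circuits.

Choose one cell in each of $S,S_1,\dots,S_{q-1}$, multiply $H(\tau z)$ by the signs of these $q$ cells, and average over $\tau$. This retains exactly the sets $e$ that meet the chosen cells an odd number of times and all other cells an even number of times. Summing over the choices yields $F+F'$, where

$$F(z)=\sum_{i\in S}z_i\,h_i(z|_{S_1},\dots,z|_{S_{q-1}}),$$

and $F'$ is a part of (2.1) in which every $e$ meets some cell at least twice. By (2.6), $\max|\nabla F'|\leq C\sqrt{\eta n}$.

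We apply Lemma 3.3 to $\gamma F$, with $\mathcal C=\bigcup_jS_j$ and with $y$ equal to $\gamma$ times the asserted field on $S$ and to zero elsewhere. All operators in its error term are diagonal. The Lipschitz bound from (2.5) therefore shows that this term is at most $C|\gamma|\,d(\Psi,\phi)$. We then apply the lemma to $\gamma F'$ with $y=0$. With high probability the distance from the rotated configuration is at most

$$(1+C|\gamma|)\,d(\Psi,\phi)+C|\gamma|\sqrt\eta ,$$

which can be made arbitrarily small in mean. The argument does not depend on the values of $\phi$ on $S$.

(ii) On the compact set $\{1\}\times\{y:|y|\leq1/\eta,\ |f(y)|\geq\eta\}$ the function $\frac\pi2\mathbf 1_{f<0}X$ is continuous. By Lemma 2.2 the flip is a uniform limit there of products of rotations that preserve reachability. By (4.8) the other sites are negligible as $\eta\to0$. ∎

To use a group of spins as the source of a field we must temporarily remove the data that it holds. This is the situation of catalytic computation [BCK+14]. We store the data in one step of a bidirectional associative memory, compare [Kos88].

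**Lemma 4.4.** *Let $A$ be a $k\times s$ matrix of independent centred Gaussian entries of variance $\nu$. Suppose that $36s\leq k\leq n$, and that $s/n$, $k/n$ and $n\nu$ have positive limits.*

*(i) With high probability, for all $z\in\{\pm1\}^s$, the vector $\operatorname{sgn}(A^{\mathsf T}\operatorname{sgn}(Az))$ differs from $z$ in at most $36s^2/k$ entries.*

*(ii) For arbitrary random sign vectors $z$ and $w$, the vectors $Az$ and $A^{\mathsf T}w$ satisfy (4.8) with $f(y)=y$.*

*Proof.* For (i) we rescale to $\nu=1$. Fix $z$, put $w=\operatorname{sgn}(Az)$, and let $\Pi$ be the projector onto $z^\perp$. Then

$$A^{\mathsf T}w=s^{-1}\|Az\|_1\,z+\Pi A^{\mathsf T}w .$$

Gaussian concentration gives $\|Az\|_1\geq k\sqrt s/2$, except with probability $\mathrm e^{-k/25}\leq\mathrm e^{-s}$. Given $Az$, the last term is Gaussian with covariance $k\Pi$. Its squared norm is thus at most $9ks$, except with probability $\mathrm e^{-2s}$. Every wrong sign contributes at least $k^2/(4s)$ to this squared norm. A union bound over the $2^s$ vectors $z$ proves (i).

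For fixed $z$ the entries of $Az$ are independent Gaussian variables with variances bounded below. The probability that for some $z$ more than $\varepsilon n$ of them lie in $(-\eta,\eta)$ is at most $4^n(C\eta)^{\varepsilon n}$. This tends to zero when $\eta$ is small. Large entries are controlled by the operator norm of $A$, which is bounded with high probability. The same argument applies to $A^{\mathsf T}$. ∎

We now fix a scheme $f$ and define its realisation for $n$ spins. Divide $(0,1]$ into intervals $B_0,\dots,B_L$ of equal length, with $B_0$ reserved as workspace. Let $\Lambda\subset\{1,\dots,L\}$, $a\in\{1,\dots,L\}\setminus\Lambda$ and $i\in B_a$. We set

$$\begin{aligned}m_i^{t,\Lambda}&=f_t\bigl(a/L,\ y_i^{0,\Lambda},\dots,y_i^{t-1,\Lambda}\bigr),\\ y_i^{t,\Lambda}&=\sum_{q=1}^Q\ \sum_{b_1<\dots<b_{q-1}}h_i\bigl(m^{t,\Lambda\cup\{a\}}|_{B_{b_1}},\dots,m^{t,\Lambda\cup\{a\}}|_{B_{b_{q-1}}}\bigr),\end{aligned}\tag{4.9}$$

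where the $b_j$ range over $\{1,\dots,L\}\setminus(\Lambda\cup\{a\})$. By induction, $m^{t,\Lambda}$ depends only on couplings that avoid the intervals $B_b$ with $b\in\Lambda$. Let $H^*$ be the part of (2.1) in which $e$ avoids $B_0$ and meets no $B_a$ twice.

**Lemma 4.5.** *For fixed $L$, $\Lambda$ and $a$, the law of $(y_i^{t,\Lambda})_{t\leq T}$ is the same for all $i\in B_a$ and converges as $n\to\infty$. Moreover,*

$$\lim_{L\to\infty}\lim_{n\to\infty}\frac1n\,\mathbb E\,H^*(m^{T,\emptyset})=\mathcal A(f).$$

*Proof.* Let $a\notin\Lambda\cup\Lambda'$ and condition on the couplings that avoid $B_a$. The vectors $(y_i^{s,\Lambda},y_i^{t,\Lambda'})_{s,t}$, $i\in B_a$, are then independent, identically distributed and centred Gaussian. The covariance of $y_i^{s,\Lambda}$ and $y_i^{t,\Lambda'}$ is

$$\sum_qq!\,c_q^2\sum_{b_1<\dots<b_{q-1}}\ \prod_j\Bigl(\frac1n\sum_{l\in B_{b_j}}m_l^{s,\Lambda\cup\{a\}}\,m_l^{t,\Lambda'\cup\{a\}}\Bigr),\tag{4.10}$$

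with $b_j\notin\Lambda\cup\Lambda'\cup\{a\}$. Suppose that all the overlaps in brackets converge in probability to constants for times $s,t<\tau$. Then so do the covariances (4.10). By the conditional law of large numbers, the same follows for the overlaps with $s,t\leq\tau$. This induction proves the first assertion. It also shows that averages over $B_a$ of bounded continuous functions of the fields converge to the corresponding Gaussian means.

Now let $L\to\infty$ with $|\Lambda|$ and $|\Lambda'|$ bounded. Omitted or coinciding indices $b_j$ change (4.10) by $O(1/L)$, and the sums over the $b_j$ are Riemann sums in the variable $x$. The same induction shows that the limiting covariances tend to $\xi'(\mathbb E\,m_sm_t)$, uniformly in $a,\Lambda,\Lambda'$.

If $e$ occurs in $H^*$ and $i\in e\cap B_a$, the messages $m^{t,\{a\}}$ do not depend on $J_e$. Hence

$$\frac{\partial m_i^{T,\emptyset}}{\partial J_e}=\sum_{t<T}\partial_{y_t}f_T\bigl(a/L,y_i^{0,\emptyset},\dots,y_i^{T-1,\emptyset}\bigr)\prod_{l\in e\setminus\{i\}}m_l^{t,\{a\}} .$$

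Gaussian integration by parts now expresses $\mathbb E H^*(m^{T,\emptyset})$ as a sum over $i$ and $t<T$. Each term is the mean of $\partial_{y_t}f_T$ at site $i$ times an expression (4.10) formed with the overlaps of $m^{t,\{a\}}$ and $m^{T,\emptyset}$. After division by $n$ the two limits give (2.4). ∎

For fixed $L$ we call a number $\tau$ *regular* if it is not an atom of any of the limiting laws of the $m_i^{t,\Lambda}$. This excludes only countably many values. The iteration (4.9) can be carried out by computing and uncomputing its messages, in the manner of [Ben73].

**Proposition 4.6.** *Let $a\in\{1,\dots,L\}\setminus\Lambda$ and let $S\subset B_a$ be an interval. Let $\phi$ be reachable and classical on all $B_b$ with $b\notin\Lambda\cup\{0,a\}$. Suppose also that it is classical, with $z_i=1$, on some interval $R\subset B_0$. Then for all $t\leq T$:*

*(i) for regular $\tau$, flipping the sites $i\in S$ with $m_i^{t,\Lambda}<\tau$ gives a reachable configuration;*

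*(ii) $y^{t,\Lambda}$ is available on $S$.*

*Proof.* We use induction on $t$, simultaneously for all $\Lambda,a,S,R$ and $\phi$. For $t=0$, (i) concerns an addressed rotation. For $t>0$ it follows from (ii) at the earlier times and Lemma 4.3(ii), condition (4.8) being ensured by Lemma 4.5. It remains to deduce (ii) from (i) at the same time $t$. The hypotheses do not involve the values of $\phi$ on $S$, so it suffices to perform the rotation on $\phi$ itself.

Write $m=m^{t,\Lambda\cup\{a\}}$. If $|f_t|\leq c$, then $m_l=\frac12\int_{-c}^c\operatorname{sgn}(m_l-\tau)\,d\tau$, and Riemann sums at regular points converge uniformly in $l$. By multilinearity and (2.5) it is therefore enough to prove the availability of

$$h(x^1,\dots,x^{q-1}),\qquad x^j=\operatorname{sgn}(m-\tau_j)|_{B_{b_j}},$$

for regular $\tau_j$ and distinct $b_j\notin\Lambda\cup\{0,a\}$. For $q=1$ this is Lemma 4.3(i), so let $q\geq2$.

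Fix disjoint intervals $K_1,\dots,K_{q-1},R_1,\dots,R_{Q-2},R'$ in $R$, and cut every $B_{b_j}$ into $M$ equal pieces. For a piece $S_j\subset B_{b_j}$ define a matrix $A$, with rows in $K_j$ and columns in $S_j$, by

$$(Az)_k=h_k(z|_{S_j},1|_{R_1},\dots,1|_{R_{Q-2}}).$$

Since $c_Q\neq0$, it satisfies the assumptions of Lemma 4.4 for large $M$. Its transpose is given by the same formula with $K_j$ and $S_j$ exchanged.

Given pieces $S_1,\dots,S_{q-1}$, we perform three steps for each $j$. Here $z$ denotes the original content of $S_j$.

1. Flip the sites $k\in K_j$ with $(Az)_k<0$. Then $K_j$ holds $w=\operatorname{sgn}(Az)$.
2. Flip the sites $l\in S_j$ with $(A^{\mathsf T}w)_l<0$.
3. Flip the sites $l\in S_j$ with $m_l<\tau_j$.

Steps 1 and 2 preserve reachability by Lemmas 4.3 and 4.4(ii). Step 3 does so by (i), applied with $\Lambda\cup\{a\}$, $b_j$, $S_j$ and $R'$ in place of $\Lambda$, $a$, $S$ and $R$. This application makes no assumption about the state of $B_a$. The piece $S_j$ now holds

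$$\tilde x^j_l=x^j_l\,z_l\,\operatorname{sgn}(A^{\mathsf T}w)_l .$$

By Lemma 4.3(i) we may rotate $S$ with the field $\gamma\,h(\tilde x^1|_{S_1},\dots,\tilde x^{q-1}|_{S_{q-1}})$. We then repeat all the flips in reverse order. Each step is an involution that leaves its own controls unchanged, so the configuration outside $S$ is restored exactly.

We do this for all $M^{q-1}$ choices of pieces. The values of $\tilde x^j$ on a piece do not depend on the other pieces chosen. The rotations therefore add up to the one with the field $\gamma\,h(\tilde x^1,\dots,\tilde x^{q-1})$. By Lemma 4.4(i), $|\tilde x^j-x^j|^2\leq C'n/M$ with high probability, where $C'$ does not depend on $M$. Letting $M\to\infty$ and using (2.5) proves (ii). ∎

Combining the two constructions we finally obtain:

**Theorem 4.7.** *Let $\xi(t)=\sum_{q=1}^Qc_q^2t^q$ with $Q\geq2$ and $c_Q\neq0$. For every $\varepsilon>0$ there exist a depth $p$ and angles $\gamma,\beta\in\mathbb R^p$, depending only on $\xi$ and $\varepsilon$, such that the state (1.1) satisfies*

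$$\lim_{n\to\infty}\frac1n\,\mathbb E\langle\Psi,\hat H\Psi\rangle\ \geq\ \mathsf{ALG}-\varepsilon .$$

*Proof.* By Proposition 2.1, Lemma 4.5 and (2.6) we can choose a scheme, and then $L$, such that

$$\lim_n\frac1n\mathbb E H^*(m^{T,\emptyset})>\mathsf{ALG}-\frac\varepsilon4,\qquad\limsup_n\frac1n\mathbb E\max|H-H^*|<\frac\varepsilon4 .$$

Here we used that the variances in $H-H^*$ sum to $O(n/L)$.

The classical configuration with all $z_i=1$ is reachable. Let $\tau_1,\dots,\tau_L$ be regular, and apply Proposition 4.6(i) with $\Lambda=\emptyset$ to $B_1,\dots,B_L$ in turn. This shows that the classical configuration with $z_i=1$ on $B_0$ and

$$z_i=\operatorname{sgn}(m_i^{T,\emptyset}-\tau_a),\qquad i\in B_a,\ a\geq1,$$

is reachable. If the $\tau_a$ are independent and uniform on $[-1,1]$, the average of $H^*(z)$ over them is $H^*(m^{T,\emptyset})$, because no term of $H^*$ contains two sites of one interval. By Fatou's lemma for bounded sequences there is thus a deterministic regular choice with

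$$\limsup_n\frac1n\,\mathbb E H(z)>\mathsf{ALG}-\frac\varepsilon2 .$$

By (3.5) some addressed circuit has a limiting energy above $\mathsf{ALG}-3\varepsilon/4$, the limit existing by Proposition 3.1. Theorem 4.2 completes the proof. ∎

## 5 Discussion

Theorem 4.7 establishes (1.2). Since $\mathcal E_p$ cannot exceed the ground state energy, the QAOA is asymptotically optimal for every mixture whose threshold equals that energy. This includes all models that satisfy the no-overlap-gap condition of [AMS21].

The result carries over to sparse problems. Consider Max-$q$-XORSAT on $(D+1)$-regular hypergraphs of large girth. For large $D$ the QAOA satisfies a fraction $\frac12+(\nu_p^{[q]}+o(1))\sqrt{q/(2D)}$ of the constraints [BFM+22]. By [BGMZ22], $\sqrt2\,\nu^{[q]}_p$ is the limiting energy for $\xi(t)=t^q$, after a rescaling of the cost angles. For every $\varepsilon>0$ a fixed depth therefore achieves, for all large $D$, an expected fraction of at least

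$$\frac12+\frac{\mathsf{ALG}-\varepsilon}2\sqrt{\frac qD},$$

where $\mathsf{ALG}$ is the threshold of the pure model of order $q$.

We have not addressed the inequality opposite to (1.2). For sparse problems with even constraints, the obstruction of [HS21] is applied to local quantum circuits in [CLSS22, JMSS22]; see the account in [CHM23]. Our result shows that the QAOA saturates that bound for even Max-$q$-XORSAT.

The construction gives no useful estimate of the depth. It also uses very long and very short pulses, on a separate scale for each of the $Q-1$ applications of Proposition 4.1. Whether the smooth angle schedules found numerically approach the threshold, and whether they do so at the power-law rates fitted in [BKS+26], remains open.

## Appendix: The threshold as a value of message passing

Here we prove Proposition 2.1. The first step is the stochastic representation of the Parisi functional, see [AC17, AMS21]. A minimax argument then takes the place of a minimiser.

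Let $W$ be a continuous centred Gaussian process on $[0,1]$, independent of $x$, with $\mathbb E W_sW_t=\xi'(\min(s,t))$. Let $\mathcal F_t$ be generated by $x$ and by the $W_s$ with $s\leq t$. For an $\mathcal F_1$-measurable variable $\sigma$ with $|\sigma|\leq1$ we put

$$r_\sigma(t)=\mathbb E\bigl(\mathbb E[\sigma|\mathcal F_t]\bigr)^2 ,$$

which is non-decreasing in $t$. Two such variables can be *mixed* by using them on complementary intervals of values of $x$, with $x$ rescaled. This produces any convex combination of the corresponding pairs $(\mathbb E\sigma W_1,r_\sigma)$.

**Lemma A.1.** *For every $\varepsilon>0$ there is a variable $\sigma$ with $\mathbb E\sigma W_1\geq\mathsf{ALG}-\varepsilon$ and $r_\sigma(t)\geq t-\varepsilon$ for all $t$.*

*Proof.* Let $\mu\geq0$ be a step function. The Cole–Hopf formula shows that $\Theta$ is continuous up to $t=1$, that $|\partial_y\Theta|\leq1$, and that $\partial_y^2\Theta$ is bounded for $t$ away from $1$. We may thus solve

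$$d\Xi_t=\xi''(t)\mu(t)\,u_t\,dt+dW_t,\qquad u_t=\partial_y\Theta(t,\Xi_t),\qquad\Xi_0=W_0 .$$

With $\sigma=\operatorname{sgn}\Xi_1$, Itô's formula gives

$$\mathbb E\,\Theta(0,W_0)=\mathbb E|\Xi_1|-\frac12\int_0^1\xi''\mu\,\mathbb Eu_t^2\,dt=\mathbb E\sigma W_1+\int_0^1\xi''\mu\;\mathbb E\bigl[u_t\sigma-\tfrac12u_t^2\bigr]dt .$$

As $u_t$ is $\mathcal F_t$-measurable, the last mean is at most $r_\sigma(t)/2$. Hence

$$\mathsf{ALG}\leq\mathsf P(\mu)\leq\mathbb E\sigma W_1+\frac12\int_0^1\xi''(t)\mu(t)\bigl(r_\sigma(t)-t\bigr)dt .\tag{A.1}$$

Fix $N$, and let $\mathcal C$ be the closure of the set of all vectors $(\mathbb E\sigma W_1,r_\sigma(1/N),\dots,r_\sigma(1))$. It is compact and convex. Given $\lambda\in[0,\infty)^N$, choose $\mu$ such that $\frac12\xi''\mu$ has integral $\lambda_j$ over $[(j-1)/N,j/N)$. Then (A.1) implies

$$\max_{(a,r)\in\mathcal C}\Bigl[a+\sum_j\lambda_j\Bigl(r_j-\frac{j-1}N\Bigr)\Bigr]\geq\mathsf{ALG}.$$

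By the minimax theorem $\mathcal C$ contains a point with $a\geq\mathsf{ALG}$ and $r_j\geq(j-1)/N$ for all $j$. The assertion follows for $N>2/\varepsilon$ from the monotonicity of $r_\sigma$. ∎

*Proof of Proposition 2.1.* Let $\varepsilon<1/4$ and $t_*=1-2\sqrt\varepsilon$. We mix the variable of Lemma A.1 with the constant $1$, giving the latter the weight $\sqrt\varepsilon$. The result satisfies

$$\mathbb E\sigma W_1\geq(1-\sqrt\varepsilon)(\mathsf{ALG}-\varepsilon),\qquad\mathbb E\bigl(\mathbb E[\sigma|x]\bigr)^2\geq\varepsilon,\qquad r_\sigma(t)\geq t+\varepsilon\quad(t\leq t_*).$$

Let $T$ be a power of two and $\Delta=t_*/T$. Let $\mathcal G_j$ be generated by $x,W_\Delta,\dots,W_{j\Delta}$, and put $M_j=\mathbb E[\sigma|\mathcal G_j]$. For large $T$,

$$\mathbb E M_j^2\geq(j+1)\Delta\qquad(0\leq j\leq T).\tag{A.2}$$

To see this, fix a dyadic grid in $[0,t_*]$ of mesh at most $\varepsilon/3$. At each of its points $j\Delta$ we have $\mathbb EM_j^2\geq j\Delta+2\varepsilon/3$ for large $T$. For $j=0$ this follows from the second inequality above, and otherwise from martingale convergence. Monotonicity in $j$ gives (A.2) once $\Delta\leq\varepsilon/3$.

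We next choose orthonormal variables $u_j\in L^2(\mathcal G_j)$, $j<T$, with $\mathbb Eu_j\sigma=\sqrt\Delta$. This can be done recursively. The orthogonal complement of $u_0,\dots,u_{j-1}$ in $L^2(\mathcal G_j)$ is infinite-dimensional, and the projection of $\sigma$ onto it has squared norm $\mathbb EM_j^2-j\Delta\geq\Delta$.

Approximate each $u_j$ in $L^2$ by a smooth compactly supported function of $(x,W_\Delta,\dots,W_{j\Delta})$. The Gram–Schmidt procedure turns these into orthonormal functions $\tilde u_j$ of the same kind. Put

$$m_j=\sqrt\Delta\,(\tilde u_0+\dots+\tilde u_j)\qquad(j<T),$$

and let $m_T$ be a smooth compactly supported approximation of $M_T$ with values in $[-1,1]$. For $i,j<T$ we have exactly $\mathbb Em_im_j=(\min(i,j)+1)\Delta$. Thus (2.3) holds with $y_j=W_{(j+1)\Delta}$, $j<T$, and we have defined a scheme.

As the approximations improve, $\mathbb Em_jm_T\to(j+1)\Delta$. Gaussian integration by parts gives

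$$\mathbb E\,m_Ty_i=\sum_{j<T}\mathbb E[\partial_{y_j}f_T]\;\mathbb E\,y_iy_j .$$

The covariance matrix on the right is fixed, and it is invertible because $\xi'$ is strictly increasing. The numbers $\mathbb E[\partial_{y_j}f_T]$ therefore remain bounded. Taking $i=T-1$ we find

$$\mathcal A(f)=\mathbb E\,m_TW_{t_*}+o(1)\ \longrightarrow\ \mathbb E\sigma W_{t_*}\geq(1-\sqrt\varepsilon)(\mathsf{ALG}-\varepsilon)-\sqrt{\xi'(1)-\xi'(t_*)} .$$

The right-hand side tends to $\mathsf{ALG}$ as $\varepsilon\to0$. ∎
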